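\documentclass[10pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb, amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}

\def\rr{\mathbb{R}}
\def\hh{\mathbb{H}}
\def\pt{\partial}
\def\lie{\mathcal{L}}
\def\id{\mathrm{id}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\textbf{Cross Curvature, Harmonic Maps and Duality}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We disprove Hamilton's conjecture that every Riemannian metric on the three-sphere is a cross curvature tensor. A Legendre transform turns the problem into the Yang--Mills equation, whose solutions we control by monotone quantities. Counterexamples exist on every closed three-manifold. The same local construction gives non-injective harmonic maps homotopic to diffeomorphisms between closed negatively curved manifolds of any dimension $n\geq3$, answering a question of Yau in dimensions three, four and five.
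\end{abstract}

\section{Introduction}

Let $h$ be a Riemannian metric on a closed connected three-manifold $M$. The \emph{prescribed cross curvature equation} for an unknown metric $g$ is
\begin{equation}\label{pcc}
X(g)=h.
\end{equation}
Here $X(g)$ is the adjugate of the tensor $P^{ij}=\frac{R}{2}g^{ij}-R^{ij}$. In an orthonormal frame diagonalizing the Ricci tensor,
\[
P=\mathrm{diag}(K_{23},K_{13},K_{12}),\qquad X(g)=\mathrm{diag}(K_{12}K_{13},\,K_{12}K_{23},\,K_{13}K_{23}),
\]
where the $K_{ij}$ are sectional curvatures. A solution of (\ref{pcc}) therefore has either positive or negative sectional curvature.

The tensor $X(g)$ is due to Chow--Hamilton \cite{CH}. They used it to define the cross curvature flow (see also \cite{DKY}), and observed that the identity map $(M,X(g))\to(M,g)$ is harmonic. Hamilton conjectured that on $S^3$, equation (\ref{pcc}) has exactly one solution for each $h$; see \cite{BP} for the history. Buttsworth--Pulemotov \cite{BP} showed that uniqueness fails. They supported the existence part by solving (\ref{pcc}) for left-invariant $h$, for $h$ near a round metric, and for a class of torus-invariant $h$. To our knowledge, existence in general has remained open. We show that it is false.

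\begin{thm}\label{thm-main}
Let $M$ be a closed connected three-manifold.
\smallskip
\par\noindent (a) Let $h_0$ be a metric on $M$ and $\varepsilon>0$. There is a metric $h$, equal to $h_0$ outside a set of volume less than $\varepsilon$, such that no metric in some $C^\infty$ neighborhood of $h$ is the cross curvature of a positively curved metric. Moreover $L^{-1}h_0\leq h\leq Lh_0$ for a universal constant $L$.
\smallskip
\par\noindent (b) There is a nonempty $C^0$ open set of metrics on $M$, none of which is the cross curvature of a negatively curved metric.
\end{thm}

No closed manifold carries metrics of both signs. Hence on every $M$, and in particular on $S^3$, equation (\ref{pcc}) has no solution for a nonempty open set of $h$.

Our approach has a parallel in the work of Fei--Picard \cite{FP} on the Anomaly flow. They dualize an equation by a Legendre transform on semi-flat Calabi--Yau manifolds, and they use the conformally balanced condition to get monotone integrals and then pointwise bounds. Equation (\ref{pcc}) is a curved version of their setting. The tensor $P$ plays the role of the form $\|\Omega\|_\omega\omega^2$, the cross curvature that of $\omega$, and the Bianchi identity that of the conformally balanced condition. The Legendre dual of (\ref{pcc}) is the Yang--Mills equation on $(M,h)$, a correspondence which in physics goes back to Lunev \cite{Lu}. The dual equation stays elliptic when $g$ degenerates, so we can estimate all solutions at once. We then insert small ``twisted balls'' into $h_0$ which force each of them to degenerate somewhere.

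The twisted balls adapt Laugesen's counterexample \cite{La} to the Rad\'o--Kneser--Choquet theorem in higher dimensions. Related phenomena for the linear conductivity equation appear in \cite{BMN,Ca,ABD}, and the linked rings in our proof of (b) are suggested by \cite{BMN}. For the nonlinear problem, the difficulty is that changing the metric at a small scale could create new solutions concentrated at that scale. We exclude them by building the twisted balls so that a monotonicity formula survives.

Twisted balls can also be built with negative curvature. Problem 111 of Yau's list \cite{Y} asks whether the harmonic map homotopic to a diffeomorphism between closed negatively curved manifolds is injective. This holds for surfaces \cite{SY1,Sa}. Farrell--Ontaneda--Raghunathan \cite{FOR} found counterexamples in dimensions $n\geq6$ by methods of high-dimensional topology; see also \cite{FJO}. We know of no earlier answer for $n=3,4,5$.

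\begin{thm}\label{thm-harm}
For each $n\geq3$ there is $R_n>0$ with the following property. Let $(M^n,g_0)$ be a closed hyperbolic manifold containing an embedded ball of radius $R_n$. Then there is a negatively curved metric $h$, equal to $g_0$ outside this ball, such that the harmonic map $(M,h)\to(M,g_0)$ homotopic to the identity is not injective.
\end{thm}

By residual finiteness, every closed hyperbolic manifold has a finite cover containing such a ball. Neither theorem decides the Chow--Hamilton conjecture on convergence of the cross curvature flow.

Section \ref{sec-dual} derives the dual equation, and Section \ref{sec-mono} contains the estimates for it. Twisted balls are constructed in Section \ref{sec-ball}. Both theorems are proved in Section \ref{sec-ex}.

\section{Semi-Flat Metrics and the Dual Equation}\label{sec-dual}

\subsection{The semi-flat model}

The \emph{conductivity} of a metric $h$ is the tensor density
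\[
\sigma_h^{ij}=\sqrt{\det h}\;h^{ij}.
\]
For a symmetric two-tensor $G$, we write $\sigma_h\cdot G=(\mathrm{tr}_hG)\,dV_h$. In dimension three $h=\adj\sigma_h$, so a metric may be specified by any positive definite conductivity. The map $\sigma\mapsto\adj\sigma$ is the Legendre map of the function $\det\sigma$.

Suppose that $h$ is a metric on a special affine three-manifold, and let $\omega=\frac i2h_{jk}dz^j\wedge d\bar z^k$ be the associated semi-flat metric, as in \cite[\S2]{FP}. Up to a constant, the coefficients of $\|\Omega\|_\omega\omega^2$ are $\sigma_h^{jk}$. Thus $\omega$ is conformally balanced exactly when $\pt_j\sigma_h^{jk}=0$, that is, when the affine coordinates are harmonic.

In the same notation, equation (\ref{pcc}) reads
\begin{equation}\label{sigmaP}
\sigma_h=\pm\sqrt{\det g}\;P,
\end{equation}
with the sign of the curvature. The contracted Bianchi identity gives $\nabla^g_j\sigma_h^{jk}=0$. This is the conformally balanced condition with the flat connection replaced by that of $g$, and it says that $\id:(M,h)\to(M,g)$ is harmonic.

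\subsection{The dual equation}

Let $(U,h)$ be an oriented Riemannian three-manifold, and let $E$ be an oriented Euclidean bundle of rank three with a metric connection $A$. We view its curvature as an $E$-valued two-form $F_A$ by writing $R^A(v,w)\zeta=\zeta\times F_A(v,w)$. The \emph{dual equation} for $A$, an $E$-valued one-form $e$ and a constant $\tau\geq0$ is
\begin{equation}\label{dual}
d_Ae=0,\qquad d_A{*e}=0,\qquad F_A=\tau\,{*e}.
\end{equation}
The Hodge star is that of $h$. For $\tau>0$ this is the Yang--Mills equation, and $\tau$ serves only to normalize $e$. We set
\[
G=\langle e(\cdot),e(\cdot)\rangle\geq0,\qquad\text{so that}\qquad\sigma_h\cdot G=|e|^2dV_h.
\]

\begin{prop}\label{prop-dual}
Let $g$ be a positively curved solution of (\ref{pcc}) on a closed oriented $M$. Let $E=(TM,g)$, let $A$ be the Levi-Civita connection, and put
\[
\tau=\Big(\int_M\sigma_h\cdot g\Big)^{1/2},\qquad e=\tau^{-1}\id_{TM}.
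\]
Then $(A,e,\tau)$ solves (\ref{dual}), $\|e\|_{L^2}=1$, and $e:TM\to E$ is invertible at every point. Moreover
\begin{equation}\label{scal}
\tau^2|e|^2dV_h=\tfrac12R_g\,dV_g.
\end{equation}
\end{prop}

\begin{proof}
The connection is torsion-free, so $d_Ae=0$. Let $v_i$ be an oriented $g$-orthonormal frame at a point which diagonalizes $P$, with dual frame $v^i$. By (\ref{sigmaP}), $*v^1=K_{23}\,v^2\wedge v^3$, and similarly for cyclic permutations. Hence
\[
F_A=\sum_{\rm cyclic}K_{23}\,v^2\wedge v^3\otimes v_1=*\,\id.
\]
The Bianchi identity $d_AF_A=0$ gives the remaining equation. Contracting (\ref{sigmaP}) with $g$ gives (\ref{scal}).
\end{proof}

\begin{rmk}
Both equations come from the functional $\int\langle e\wedge F_A\rangle-\frac12|e|^2dV_h$. Eliminating $e$ is a Legendre transform and yields the Yang--Mills energy. Eliminating $A$ is possible when $e$ is an oriented isomorphism, and yields $\frac12\int(R_G\,dV_G-\sigma_h\cdot G)$.
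\end{rmk}

\section{Monotone Quantities and A Priori Bounds}\label{sec-mono}

Let $(A,e,\tau)$ solve (\ref{dual}). The first two equations give $\nabla^iG_{ij}=\frac12\nabla_j|e|^2$, where $\nabla$ is the connection of $h$. Also $\lie_Z\sigma_h=\sqrt{\det h}\,(\dv Z\,h^{ij}-\nabla^iZ^j-\nabla^jZ^i)$. Integration by parts therefore yields
\begin{equation}\label{stress}
\int\chi\,(\lie_Z\sigma_h)\cdot G=\int\big(2G(Z,\nabla\chi)-|e|^2Z\chi\big)\,dV_h
\end{equation}
for every vector field $Z$ and compactly supported function $\chi$. We first use this to get a pointwise bound which is linear in $\tau$.

\begin{prop}\label{prop-sup}
Suppose $(A,e,\tau)$ solves (\ref{dual}) on $(U,h)$ and $\|e\|_{L^2(U)}\leq1$. For each compact $W\subset U$,
\[
\sup_W|e|\leq C(1+\tau),\qquad\|e\|_{L^4(W)}\leq C(1+\tau)^{1/2}.
\]
The constant depends only on $W$, $U$ and $h$, and is locally uniform in $h$ for the $C^\infty$ topology.
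\end{prop}

\begin{proof}
In a small geodesic ball centered near $W$, the field $Z=r\pt_r$ satisfies $\lie_Z\sigma_h\geq(1-Cr^2)\sigma_h$. Put $\mathcal E(s)=\int_{B_s}|e|^2$ and let $\chi$ tend to the indicator function of $B_s$ in (\ref{stress}). We get $(1-Cs^2)\mathcal E(s)\leq s\mathcal E'(s)$. Thus $\exp(Cs^2)\,\mathcal E(s)/s$ is nondecreasing, as in Price's formula \cite{Pr}, and
\begin{equation}\label{morrey}
\mathcal E(s)\leq Cs\qquad\text{for }s\leq s_0,
\end{equation}
where $s_0>0$ is small and fixed. The Weitzenb\"ock formula for the $A$-harmonic form $e$ gives
\[
\Delta|e|^2\geq-C(1+\tau|e|)\,|e|^2.
\]

Fix $x\in W$ with $e(x)\neq0$, and let $x_0$ maximize $(s_0-\dist(x,\cdot))|e|$ on $B_{s_0}(x)$. Put $\rho=s_0-\dist(x,x_0)$, $m=|e|(x_0)$ and $s=\min\{\rho/2,(\tau m)^{-1/2}\}$. On $B_s(x_0)$ we have $|e|\leq2m$, so $\Delta|e|^2\geq-Cs^{-2}|e|^2$ there. The mean value inequality and (\ref{morrey}) give $m^2\leq Cs^{-2}$. Hence $m\leq C/\rho+C\sqrt{\tau m}$, and
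\[
s_0|e|(x)\leq\rho m\leq C(1+\tau).
\]
The $L^4$ bound follows by interpolation.
\end{proof}

To bound $\tau$ we return to the metric $g$. Petrunin \cite{Pe} proved that on a complete $n$-manifold with sectional curvature at least $-1$, the integral of the scalar curvature over any unit ball is at most a constant $C(n)$. By scaling, a closed positively curved three-manifold satisfies
\begin{equation}\label{petrunin}
\int_{B_\rho}R_g\,dV_g\leq C\rho\qquad\text{for all }\rho>0.
\end{equation}

\begin{lem}\label{lem-tau}
Let $h_0$ be a reference metric. Let $W$ be either $M$ or a compact connected domain with smooth boundary. In the setting of Proposition \ref{prop-dual},
\[
\tau\int_W|e|_h^2\,dV_h\leq C(W,h_0)\,\|e\|_{L^4(W,h_0)}.
\]
\end{lem}

\begin{proof}
For $q\in W$, the function $\dist_g(q,\cdot)$ has $h_0$-gradient at most $\tau|e|_{h_0}$. By Morrey's inequality, $W$ lies in a $g$-ball of radius $C\tau\|e\|_{L^4(W,h_0)}$. Now combine (\ref{scal}) and (\ref{petrunin}).
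\end{proof}

Let $C_0=C(M,h_0)$ be the constant of this lemma. Define $\mathcal K(h_0)$ to be the $C^0$ closure of the set of tensors $G$ arising from solutions of (\ref{dual}) on $(M,h_0)$ with
\begin{equation}\label{class}
\|e\|_{L^2}=1,\qquad\tau\leq C_0\|e\|_{L^4}.
\end{equation}
Here $e$ need not be invertible, and $\tau$ may vanish.

\begin{cor}\label{cor-compact}
The set $\mathcal K(h_0)$ is compact in $C^0$ and does not contain $0$.
\end{cor}

\begin{proof}
Proposition \ref{prop-sup} and (\ref{class}) give $\tau\leq C(1+\tau)^{1/2}$. So $\tau$, $|e|$ and $|F_A|$ are bounded. In radial gauge on balls of a fixed small radius, $A$ is bounded, and hence so are $de$ and $d{*e}$. Elliptic estimates bound $e$ in $W^{1,4}_{loc}$, and thus $G$ in $C^{1/4}(M)$. Finally, $\int\sigma_{h_0}\cdot G=1$ on $\mathcal K(h_0)$.
\end{proof}

\section{Twisted Balls}\label{sec-ball}

\subsection{Rearranging boundary values}

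Let $n\geq3$. Define $\phi:S^{n-1}\to\{\pm1\}$ by $\phi(\theta)=1$ if $|\theta^1|>1/2$, and $\phi(\theta)=-1$ otherwise.

\begin{lem}\label{lem-psi}
(a) The harmonic extension $H_\phi$ of $\phi$ to the unit ball of $\rr^n$ or of $\hh^n$ has a nondegenerate critical point at the center.
\smallskip
\par\noindent (b) There are diffeomorphisms $\psi_j$ of $S^{n-1}$, isotopic to the identity, which converge in $L^1$ to $(\phi,0,\dots,0)$.
\end{lem}

\begin{proof}
(a) Since $\phi$ is even, the center is critical. The Hessian there comes from the spherical harmonic of degree two in $\phi$. By symmetry this is a multiple of $(\theta^1)^2-1/n$. The multiple is positive, because the mean of $(\theta^1)^2$ over $\{\phi=1\}$ exceeds its mean over the sphere. The quadratic form $(x^1)^2-|x|^2/n$ is nondegenerate.

(b) Since $n\geq3$, we can join the two caps of $\{\phi=1\}$ by an arbitrarily thin tube to obtain a smooth closed disc. Move this disc onto the hemisphere $\{\theta^1\geq0\}$ by an ambient isotopy. Then follow the gradient flow of $(\theta^1)^2$ for a long time.
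\end{proof}

\subsection{The model conductivity}

Let $I$ be the Euclidean conductivity on $\rr^3$, and let $\dot H^1$ be the completion of $C_c^\infty(\rr^3)$ in the norm $\|dV\|_{L^2}$. Suppose that $\sigma$ is bounded, uniformly positive and equal to $I$ outside a compact set. For each covector $\xi$, the Lax--Milgram lemma gives a unique function $f_\xi$ with
\[
\dv(\sigma\,df_\xi)=0,\qquad f_\xi-\xi\cdot x\in\dot H^1.
\]
It depends linearly on $\xi$.

\begin{prop}\label{prop-model}
There are a smooth conductivity $\sigma_*$ and a smooth vector field $Z$ on $\rr^3$ such that:
\begin{itemize}
\item[(i)] $Z(0)=0$, and $\sigma_*=I$, $Z=x^i\pt_i$ for $|x|\geq2$;
\item[(ii)] $\lie_Z\sigma_*\geq\sigma_*$;
\item[(iii)] $f_\xi$ has a nondegenerate critical point for all $\xi$ in an open cone $\mathcal C$ containing $dx^1$.
\end{itemize}
\end{prop}

\begin{proof}
By Lemma \ref{lem-psi}, there is $\psi$ isotopic to the identity such that the Euclidean harmonic extension $H$ of $x^1\circ\psi$ has a nondegenerate critical point in the open unit ball $B$. Use the isotopy to define a diffeomorphism $\Psi$ of $\rr^3$ which preserves $|x|$, is the identity near $0$, and satisfies $\Psi(r\theta)=r\psi^{-1}(\theta)$ for $r\geq1/2$. Put
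\[
\sigma_1=\Psi^*I,\qquad Z=\Psi^*(x^i\pt_i).
\]
Since $\lie_{x^i\pt_i}I=I$, we have $\lie_Z\sigma_1=\sigma_1$. For $r\geq1/2$ the map $\Psi$ commutes with dilations, so $Z=x^i\pt_i$ there.

Choose $\kappa>0$ with $\kappa\sigma_1\leq I$. Let $\chi(r)$ be smooth and nondecreasing, equal to $0$ for $r\leq1$ and to $1$ for $r\geq1+\epsilon$, where $\epsilon<1$. Set
\[
\sigma_*=(1-\chi)\kappa\sigma_1+\chi I.
\]
Then (i) holds, and (ii) follows from
\[
\lie_Z\sigma_*=\sigma_*+r\chi'\,(I-\kappa\sigma_1).
\]

For (iii) it suffices to treat $\xi=dx^1$, because nondegenerate critical points persist under $C^2$ perturbations. As $\epsilon\to0$, $\sigma_*$ converges boundedly almost everywhere to the conductivity $\sigma^\kappa$ equal to $\kappa\sigma_1$ in $B$ and to $I$ outside. Let $f^\kappa$ be the solution for $\sigma^\kappa$. The energy estimate gives $f_\xi-f^\kappa\to0$ in $\dot H^1$, and hence in $C^2_{loc}(B)$.

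Next let $\kappa\to0$. Define
\[
f^0=\tfrac32H\circ\Psi\ \text{ in }B,\qquad f^0=x^1\big(1+\tfrac12|x|^{-3}\big)\ \text{ outside }B.
\]
This function is continuous. Outside $B$ it is harmonic, with zero normal derivative on $\pt B$. Hence $w=f^\kappa-f^0\in\dot H^1$ satisfies
\[
\int_{\rr^3}\sigma^\kappa(dw,dw)=-\kappa\int_B\sigma_1(df^0,dw).
\]
By Young's inequality and the trace inequality,
\[
\int_{\pt B}w^2\leq C\int_{\rr^3\setminus B}|dw|^2\leq C\kappa.
\]
Since $w\circ\Psi^{-1}$ is harmonic in $B$, we get $f^\kappa\to\frac32H\circ\Psi$ in $C^2_{loc}(B)$. So (iii) holds if we take first $\kappa$ and then $\epsilon$ small.
\end{proof}

We fix $\sigma_*$, $Z$ and $\mathcal C$ from now on.

\subsection{Shrinking the model}

Let $a_j$ be conductivities on a closed ball $\bar B_{2s}\subset\rr^3$ which converge smoothly to a conductivity $a$ with $a(0)=I$. Let $\delta_j\to0$, and set
\[
q_j(x)=(\sigma_*-I)(x/\delta_j),\qquad\sigma_j=a_j+q_j.
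\]
For large $j$ these $\sigma_j$ are uniformly positive. We regard a one-form $\omega$ as the vector of its coefficients, and write
\[
[\omega]_j=\|\omega\|_{L^2(B_{2s})}+\|d\omega\|_{L^4(B_{2s})}+\|\dv(\sigma_j\omega)\|_{L^4(B_{2s})}.
\]

\begin{lem}\label{lem-linear}
(a) For large $j$ we have $\sup_{B_s}|\omega|\leq C[\omega]_j$, with $C$ independent of $j$.
\smallskip
\par\noindent (b) Suppose that $[\omega_j]_j$ is bounded. Then along a subsequence, $\omega_j$ converges in $L^2(B_s)$ to a continuous form $\omega_\infty$, and
\[
\omega_j(\delta_jy)\to df_\xi(y),\qquad\xi=\omega_\infty(0),
\]
locally uniformly in $y\in\rr^3$.
\end{lem}

\begin{proof}
Let $v\in H^1_0(B_{2s})$ solve $\dv(a_j\,dv)=-\dv(q_j\omega)$, and put $\omega'=\omega-dv$. Then
\[
\|\omega'\|_{L^2}\leq C\|\omega\|_{L^2},\qquad d\omega'=d\omega,\qquad\dv(a_j\omega')=\dv(\sigma_j\omega).
\]
This is an elliptic system for $\omega'$ with uniformly smooth coefficients. The interior $W^{1,4}$ estimate gives
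\begin{equation}\label{regpart}
\|\omega'\|_{C^{1/4}(B_s)}\leq C[\omega]_j.
\end{equation}
The equation for $v$ can be rewritten as $\dv(\sigma_j\,dv)=-\dv(q_j\omega')$. Thus $V(y)=\delta_j^{-1}v(\delta_jy)$ has zero boundary values and satisfies
\begin{equation}\label{rescaled}
\dv\big(\sigma_j(\delta_jy)\,dV\big)=-\dv\big((\sigma_*-I)(y)\,\omega'(\delta_jy)\big).
\end{equation}
The field on the right is supported in $\{|y|\leq2\}$ and has $C^{1/4}$ norm at most $C[\omega]_j$. Testing with $V$ gives $\|dV\|_{L^2}\leq C[\omega]_j$. The coefficients on the left are uniformly elliptic and uniformly Lipschitz. So Schauder estimates on unit balls give
\begin{equation}\label{corrector}
\|dV\|_{C^{1/4}(B_{s/\delta_j})}\leq C[\omega]_j.
\end{equation}
Together with (\ref{regpart}), this proves (a).

In (b), pass to a subsequence for which $\omega_j'$ converges uniformly on $B_s$ to some $\omega_\infty$. Since $\|dv_j\|_{L^2}\leq C\delta_j^{3/2}$, we have $\omega_j\to\omega_\infty$ in $L^2(B_s)$. Extend $V_j$ by zero. We may assume that $V_j\to V_\infty$ weakly in $\dot H^1$ and, by (\ref{corrector}), that $dV_j\to dV_\infty$ locally uniformly. The limit of (\ref{rescaled}) is $\dv(\sigma_*(\xi+dV_\infty))=0$. Hence $\xi+dV_\infty=df_\xi$.
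\end{proof}

The lemma also holds with $\sigma_*$ replaced by $I$. We use this version on balls where nothing has been inserted.

\section{Counterexamples}\label{sec-ex}

\subsection{Positive curvature}

We prove Theorem \ref{thm-main}(a). By Synge's theorem we may assume that $M$ is oriented.

\medskip\noindent\emph{Step 1. Placing the twisted balls.}
Call a \emph{site} a triple consisting of a point $p\in M$, an $h_0$-orthonormal frame at $p$, and a vector $w\in T_pM$. A site \emph{detects} a continuous tensor $G$ if the covector $G_p(w,\cdot)$, written in the frame, lies in $\mathcal C$. Every nonzero $G$ is detected by some site, and detection is an open condition jointly in the site and in $G\in C^0$.

By Corollary \ref{cor-compact}, we can cover $\mathcal K(h_0)$ by finitely many open sets $\mathcal U_i$, such that all of $\mathcal U_i$ is detected by every site in some nonempty open set. So we can choose finitely many sites, with distinct base points $p_i$ and vectors $w_i$, such that each $G\in\mathcal K(h_0)$ is detected by one of them.

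In the normal coordinates defined by the frame at $p_i$, put
\[
q_\delta(x)=(\sigma_*-I)(x/\delta),
\]
and extend $q_\delta$ by zero to $M$. For small $\delta$, $\sigma_{h_0}+q_\delta$ is the conductivity of a metric $h_\delta$ with $L^{-1}h_0\leq h_\delta\leq Lh_0$, where $L$ depends only on $\sigma_*$. It equals $h_0$ outside the balls $B_{2\delta}(p_i)$. We claim that $h=h_\delta$ has the required property for all small $\delta$.

Suppose not. Then there are $\delta_j\to0$, conductivities $a_j\to\sigma_{h_0}$ in $C^\infty$, and positively curved metrics $g_j$ such that $h_j=X(g_j)$ has conductivity $\sigma_j=a_j+q_{\delta_j}$. Let $(A_j,e_j,\tau_j)$ be given by Proposition \ref{prop-dual}. The constants in the next two steps may depend on the sites, but not on $j$.

\medskip\noindent\emph{Step 2. The numbers $\tau_j$ are bounded.}
Near $p_i$, let $Z_j(x)=\delta_jZ(x/\delta_j)$. Then $|Z_j|\leq C|x|$ and $|\pt Z_j|\leq C$. Write $\sigma_j=\sigma_*(x/\delta_j)+(a_j-I)$. Proposition \ref{prop-model}(ii) gives
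\[
\lie_{Z_j}\sigma_j\geq\sigma_*(x/\delta_j)-\big(C|x|^2+o(1)\big)I\geq c\,\sigma_j
\]
on disjoint balls $B_{2s}(p_i)$ of a fixed small radius, for large $j$. Apply (\ref{stress}) with a cutoff which equals $1$ on $B_s(p_i)$ and is supported in $B_{2s}(p_i)$. We get
\[
\int_{B_s(p_i)}|e_j|^2\leq C\int_{B_{2s}(p_i)\setminus B_s(p_i)}|e_j|^2.
\]
Since $\|e_j\|_{L^2}=1$, the connected domain $W=M\setminus\bigcup_iB_s(p_i)$ satisfies $\int_W|e_j|^2\geq c>0$. The metrics $h_j$ converge smoothly near $W$. Lemma \ref{lem-tau} and Proposition \ref{prop-sup} now give $\tau_j\leq C(1+\tau_j)^{1/2}$. We may therefore assume that $\tau_j\to\tau<\infty$.

\medskip\noindent\emph{Step 3. Passing to the limit.}
We use Uhlenbeck's theorem \cite{U} in the following form. If $\|F_A\|_{L^{3/2}}$ is below a universal constant on a ball in $\rr^3$, then there is a gauge on that ball in which $d^*A=0$ for the Euclidean metric and $\|A\|_{W^{1,2}}\leq C\|F_A\|_{L^2}$.

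By Step 2, $\|F_{A_j}\|_{L^2}$ is bounded. H\"older's inequality shows that the theorem applies on all sufficiently small coordinate balls, uniformly in $j$. Choose finitely many such balls whose concentric halves cover $M$. We arrange that each ball either is centered at some $p_i$, in the coordinates above, or has closure disjoint from all $p_i$.

Let $N_j=\sup_M|e_j|$, and let $\omega$ be one of the three components of $e_j$ in one of these gauges. By (\ref{dual}),
\[
\|d\omega\|_{L^4}+\|\dv(\sigma_j\omega)\|_{L^4}\leq C\|A_j\|_{L^6}\|e_j\|_{L^{12}}\leq CN_j^{5/6}.
\]
Lemma \ref{lem-linear}(a) gives $N_j\leq C(1+N_j^{5/6})$. Thus $N_j$ is bounded, and Lemma \ref{lem-linear}(b) applies.

Along a subsequence, on each half ball, $A_j\to A$ weakly in $W^{1,2}$ and strongly in $L^4$, and $e_j\to e$ in every $L^p$ with $p<\infty$. The form $e$ is continuous. Since $h_j\to h_0$ boundedly almost everywhere, the limit solves (\ref{dual}) weakly for $h_0$. Together with $d^*A=0$ this is an elliptic system, and bootstrapping from $A\in L^6$ and $e\in L^\infty$ shows that $A$ and $e$ are smooth. The transition functions between our gauges are bounded in $W^{1,6}$. They subconverge uniformly to transition functions relating the limits, which are then also smooth.

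We obtain a solution $(A,e,\tau)$ on all of $(M,h_0)$ with $\|e\|_{L^2}=1$. Lemma \ref{lem-tau} with $W=M$ gives $\tau_j\leq C_0\|e_j\|_{L^4(M,h_0)}$, where $C_0$ does not depend on the sites. So the limit satisfies (\ref{class}), and its tensor $G$ belongs to $\mathcal K(h_0)$.

\medskip\noindent\emph{Step 4. The contradiction.}
One of our sites detects $G$, say the one at $p_i$. Work in the gauge around $p_i$. Put $\zeta=e(w_i)\in\rr^3\setminus\{0\}$ and $\omega_j=\langle e_j,\zeta\rangle$. The limit of $\omega_j$ has the value $\xi=G_{p_i}(w_i,\cdot)\in\mathcal C$ at the origin. By Lemma \ref{lem-linear}(b), $\omega_j(\delta_jy)\to df_\xi(y)$ locally uniformly.

The form $df_\xi$ has a nondegenerate zero, which has local degree $\pm1$. Hence $\omega_j$ has a zero for large $j$. At that point the image of $e_j$ is orthogonal to $\zeta$. This contradicts the invertibility of $e_j$. \qed

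\subsection{Negative curvature}

We prove Theorem \ref{thm-main}(b). We may assume that $M$ carries a negatively curved metric, so that its universal cover $\tilde M$ is diffeomorphic to $\rr^3$. We construct $h$ such that $\id:(M,h)\to(M,g)$ is not harmonic for any negatively curved $g$.

Let $\alpha_1,\dots,\alpha_k$ be nontrivial generators of $\Gamma=\pi_1(M)$. Choose a small circle $L_0\subset\tilde M$. For $1\leq i\leq k$, choose a closed curve $L_i\subset\tilde M$ which has nonzero linking number with both $L_0$ and $\alpha_iL_0$. In general position, $L_0,\dots,L_k$ project injectively to disjoint circles in $M$.

Thicken these circles to disjoint closed tubes $T_i\cong(\rr/\mathbb Z)\times D^2$ with coordinates $(t,y)$. Fix a metric $h_0$ and a nonnegative bump function $\beta(y)$ of integral one. Define $h$ by
\[
\sigma_h=\sigma_{h_0}+\Lambda\,\beta(y)\,\pt_t\otimes\pt_t\quad\text{on each }T_i,\qquad\sigma_h=\sigma_{h_0}\quad\text{elsewhere}.
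\]
The constants below are independent of $\Lambda>0$ and of $g$.

Let $g$ be negatively curved. Let $\ell_i(y)$ be the $g$-length of the circle $(\rr/\mathbb Z)\times\{y\}$ in $T_i$, and let $\ell=\min_y\sum_i\ell_i(y)>0$. By Cauchy--Schwarz,
\begin{equation}\label{lower}
\int_M\sigma_h\cdot g\geq\Lambda\int_{D^2}\beta\sum_i\ell_i^2\,dy\geq\frac{\Lambda\ell^2}{k+1}.
\end{equation}

Fix a minimizing $y$, and let $L_i'$ be the corresponding parallel copy of $L_i$. Choose $x\in L_0'$. The closed $g$-ball of radius $\ell_0(y)$ about $x$ is contractible and contains $L_0'$. Since the linking number is nonzero, $L_i'$ meets this ball. Likewise it meets the translate of the ball by $\alpha_i$. Therefore
\begin{equation}\label{displace}
\dist_g(x,\alpha_ix)\leq2\ell,\qquad1\leq i\leq k.
\end{equation}

The tubes lift homeomorphically to $\tilde M$. So we can fix, independently of $g$, a nonnegative $\eta\in C_c^\infty(\tilde M)$ which is locally constant over the tubes and satisfies $\sum_{\alpha\in\Gamma}\eta\circ\alpha=1$. Let $\Phi(z)$ be the $g$-barycenter of the probability measure
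\[
\sum_{\alpha\in\Gamma}\eta(\alpha^{-1}z)\,\delta_{\alpha x}.
\]
The map $\Phi$ is equivariant, so it descends to a self-map of $M$ homotopic to the identity. It is constant on each tube.

In a Hadamard manifold the barycenter is $1$-Lipschitz for the $L^1$ Wasserstein distance \cite{St}. For $z$ near a fixed compact fundamental domain, only a fixed finite set of $\alpha$ occurs in the sum. By (\ref{displace}), the corresponding points $\alpha x$ lie within $C\ell$ of $x$. Hence $\Phi:(M,h_0)\to(M,g)$ is $C\ell$-Lipschitz, and
\begin{equation}\label{upper}
\int_M\sigma_h\cdot\Phi^*g=\int_M\sigma_{h_0}\cdot\Phi^*g\leq C\ell^2.
\end{equation}

A harmonic map into a nonpositively curved manifold minimizes energy in its homotopy class, since energy is convex along geodesic homotopies. For large $\Lambda$, (\ref{lower}) and (\ref{upper}) show that the identity is not harmonic. After increasing $\Lambda$, the same is true for every conductivity between $\frac12\sigma_h$ and $2\sigma_h$. \qed

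\subsection{Non-injective harmonic maps}

We prove Theorem \ref{thm-harm}. The metric $h$ consists of a core, a thin twisted shell and an exterior. Twisting a shell in negative curvature is a device of Farrell--Jones \cite{FJ}. Here the twist is isotopic to the identity, so it does not change the smooth structure.

Write $g_0=ds^2+\sinh^2\!s\,d\theta^2$ in polar coordinates on the embedded ball. Let $\iota:S^{n-1}\to\hh^n$ parametrize the sphere $\{s=1\}$. We use two standard facts:
\begin{itemize}
\item A metric $dr^2+f(r)^2d\theta^2$ is negatively curved where $f'>1$ and $f''>0$.
\item The distance between two harmonic maps into $\hh^n$ is subharmonic \cite{SY2}, and harmonic maps into a bounded subset of $\hh^n$ satisfy interior estimates of all orders \cite{Ch}. So on a fixed ball, if the distance between the boundary values of $u_j$ and of a bounded harmonic map $u$ tends to zero in $L^1$, then the harmonic maps $u_j$ converge to $u$ in $C^2_{loc}$.
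\end{itemize}

\medskip\noindent\emph{Step 1. The core.}
Let $K$ be a closed hyperbolic ball of radius one. Let $c$ be the unit speed geodesic with $c(\pm1)=\iota(\pm1,0,\dots,0)$. Let $\pi:\hh^n\to\rr$ be the parameter of the nearest point on $c$, which is a smooth submersion.

Take $\psi_j$ from Lemma \ref{lem-psi}. There are harmonic maps $K\to\hh^n$, smooth up to the boundary, with boundary values $\iota\circ\psi_j$ \cite{Ha}. By the second fact, they converge in $C^2_{loc}$ to the harmonic map $c\circ H_\phi$. We can therefore fix $\psi=\psi_j$ such that the harmonic extension $v_K$ of $\iota\circ\psi$ has the following property: $\pi\circ v_K$ has a nondegenerate interior critical point.

\medskip\noindent\emph{Step 2. The exterior.}
We build a metric on $M\setminus\{s<1\}$ for which the identity map to $g_0$ is harmonic. Given $p_0\in(0,1)$, choose a smooth function $p:[1,\infty)\to[p_0,1]$ with
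\[
p=p_0\text{ on }[1,2],\qquad p=1\text{ for }s\geq R-1,\qquad|(\log p)_s|+|(\log p)_{ss}|\leq\epsilon.
\]
Here $\epsilon$ is a small constant depending on $n$, and $R=R(p_0)$ is large. Assume that the embedded ball has radius $R$. Define $w$, $f$ and a new radial coordinate $r$ by
\[
w=\frac{\cosh s}{(n-2)p}\big(n-1-p^2-pp_s\tanh s\big),\qquad\frac{f_s}f=\frac w{p\sinh s},\qquad dr=\frac{f\,ds}{p\sinh s}.
\]
The value $f_1$ of $f$ at $s=1$ will be fixed in Step 3. Put $h=dr^2+f^2d\theta^2$.

With primes denoting $d/dr$, we have $f'=w$ and $s'=p\sinh s/f$. Thus
\[
(f^{n-1}s')'=\frac{p\sinh s}f\,\big(f^{n-2}p\sinh s\big)_s=(n-1)f^{n-3}\sinh s\cosh s,
\]
which is the harmonic map equation for the identity. Also $w(1)\geq1/p_0>1$ and $(\log w)_s\geq\tanh1-C\epsilon>0$, so $h$ is negatively curved. For $s\geq R-1$ we have $f=\lambda\sinh s$ and $h=\lambda^2g_0$ for a constant $\lambda$. We extend $h$ by $\lambda^2g_0$ outside the ball.

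\medskip\noindent\emph{Step 3. The shell.}
Let $\gamma_t$, $t\in[0,1]$, be a smooth path of metrics on $S^{n-1}$ from $\psi_*d\theta^2$ to $d\theta^2$, constant near its ends. Put $f_0=\sinh1$, and consider
\begin{equation}\label{middle}
dr^2+4f_0^2e^{2N\Lambda r}\gamma_{\Lambda r},\qquad0\leq r\leq1/\Lambda.
\end{equation}
The level sets of $r$ have shape operator $\Lambda S_t$, where $t=\Lambda r$ and $S_t=N+\frac12\gamma_t^{-1}\dot\gamma_t$. Fix $N$ so large that $S_t$ and $\dot S_t+S_t^2$ are positive definite.

By the Riccati, Gauss and Codazzi equations, the curvature operator has radial block $-\Lambda^2(\dot S_t+S_t^2)$, tangential block $-\Lambda^2S_t\wedge S_t+O(1)$, and mixed block $O(\Lambda)$. It is negative definite for large $\Lambda$. Near the two ends, (\ref{middle}) is a warped product over a round sphere.

Set $f_1=4f_0e^N$ and $p_0=(f_1N\Lambda)^{-1}$. Attach $K$ to the inner end of (\ref{middle}) through a warped product layer in which $f$ increases from $f_0$ to $2f_0$, identifying $\theta\in\pt K$ with $\psi(\theta)$. Attach the exterior to the outer end through a layer in which $f$ increases from $f_1/2$ to $f_1$.

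In each layer the germs of $f$ at the two ends are prescribed and have $f''>0$. For large $\Lambda$, their slopes satisfy $w_+\geq2w_->2$ and $w_+\geq\Lambda$. Two such germs, whose values differ by $b>0$, can be joined with $f''>0$ on an interval of any length strictly between $b/w_+$ and $b/w_-$. We take the length $3b/(2w_+)$.

The result is a smooth negatively curved metric $h$. Since $\psi$ is isotopic to the identity, the underlying manifold is diffeomorphic to $M$ by a map which is the identity on the exterior. Call the union of (\ref{middle}) and the two layers the \emph{shell}. It has thickness $O(1/\Lambda)$, and the metrics on its level spheres lie in a $C^\infty$ compact set independent of $\Lambda$. All constants below are independent of $\Lambda$ and $M$.

\medskip\noindent\emph{Step 4. Comparison.}
Define $v:(M,h)\to(M,g_0)$ to be $v_K$ on the core, $(r,\theta)\mapsto\iota(\theta)$ on the shell, and the identity on the exterior. This map is continuous, piecewise smooth and homotopic to the identity. Its tension field vanishes off the shell and is bounded by $C$ on it. Its normal derivative jumps by at most $C$ across each boundary sphere of the shell.

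Let $u$ be the harmonic map homotopic to $v$ \cite{ES}. Let $u_t$ be the geodesic homotopy from $v$ to $u$, and let $\rho=|\pt_tu_t|$ be the distance between their equivariant lifts. Write $\bar\rho(r)=\int_{S^{n-1}}\rho(r,\theta)\,d\theta$, and let $m$ be the maximum of $\bar\rho$ over the shell. We show that $m\to0$ as $\Lambda\to\infty$.

A normal Jacobi field $J$ along a geodesic $[0,1]\to\hh^n$ of length $\rho$ satisfies
\[
\langle J,\dot J\rangle\Big|_0^1=\rho\,\frac{(|J(0)|^2+|J(1)|^2)\cosh\rho-2\langle J(0),J(1)\rangle}{\sinh\rho}\geq\rho\tanh(\rho/2)\,|J(0)|^2,
\]
where the endpoints are compared by parallel transport. Apply this to the normal parts of $du_t$. The tangential parts contribute $|\nabla\rho|^2$. So $\mathcal E(t)=\frac12\int|du_t|^2$ satisfies
\[
\int_M|\nabla\rho|^2+\rho\tanh(\rho/2)\,|dv^\perp|^2\leq\mathcal E'(1)-\mathcal E'(0),
\]
where $\perp$ denotes the component normal to the geodesic. Since $u$ is harmonic, $\mathcal E'(1)=0$. Integration by parts on the three pieces gives $|\mathcal E'(0)|\leq Cm$. Hence
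\begin{equation}\label{convex}
\int_M|\nabla\rho|^2+\rho\tanh(\rho/2)\,|dv^\perp|^2\leq Cm.
\end{equation}

On the annulus $1\leq s\leq2$ we have
\[
|dv^\perp|^2\geq\frac{(n-2)\sinh^2s}{f^2},\qquad dV_h=\frac{f^n}{p_0\sinh s}\,ds\,d\theta,\qquad f\geq f_1.
\]
By (\ref{convex}), some level sphere of this annulus satisfies $\int\rho\tanh(\rho/2)\,d\theta\leq Cm/\Lambda$. Since $\rho\tanh(\rho/2)$ is comparable to $\min\{\rho,\rho^2\}$, on this sphere
\[
\bar\rho\leq C\big(m/\Lambda+\sqrt{m/\Lambda}\,\big).
\]
The shell has thickness $O(1/\Lambda)$. Over the annulus, $\int f^{1-n}dr\leq C/\Lambda$, because $f'\geq1/p_0$ and $n\geq3$. By Cauchy--Schwarz along radial lines and (\ref{convex}), the oscillation of $\bar\rho$ over the shell and the annulus is at most $C\sqrt{m/\Lambda}$. Therefore
\[
m\leq C\big(m/\Lambda+\sqrt{m/\Lambda}\,\big),
\]
and so $m\leq C/\Lambda$ for large $\Lambda$.

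\medskip\noindent\emph{Step 5. Conclusion.}
By Step 4, $\rho\to0$ in $L^1(\pt K)$. So the lift $\tilde u:K\to\hh^n$ converges to $v_K$ in $C^2_{loc}$ as $\Lambda\to\infty$, uniformly in $M$. Fix $\Lambda$ so large that $F=\pi\circ\tilde u$ has a nondegenerate interior critical point $z$, and set $R_n=R(p_0)$.

Suppose that $u$ were injective. By invariance of domain, $\tilde u$ would be a homeomorphism near $z$. Since $\pi$ is a submersion, the set $\{F\leq F(z)\}$ would be locally a half-space with $z$ on its boundary, and its local homology at $z$ would vanish. By the Morse lemma, however, this local homology is $\mathbb Z$ in the degree equal to the index of $z$. Hence $u$ is not injective.

Finally, replacing $h$ by $\lambda^{-2}h$ does not change $u$, and makes $h=g_0$ outside the ball. \qed

\end{document}
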